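\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\scP}{\mathscr P}
\newcommand{\scT}{\mathscr T}
\newcommand{\scZ}{\mathscr Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\bg}{\boldsymbol g}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Superlinear growth of resonances in strips]{Superlinear growth of resonances in strips for convex co-compact hyperbolic surfaces}
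\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For almost every convex co-compact hyperbolic surface, we show that the number of resonances of height at most $R$ in a fixed strip exceeds $cR\log R$ along a sequence $R\to\infty$. We also obtain a linear lower bound of this type in the half-plane $\Re s\geq\sigma$, for every $\sigma<0$. When the traces of the group are integers and the limit set has dimension $\delta>3/4$, we prove the lower bound $R^{\delta+1/4-\eps}$ for all large $R$. The bounds known so far were sublinear. The proofs use the trace formula at times of order $\log R$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X=\Gamma\backslash\HH^2$ be an orientable convex co-compact hyperbolic surface of infinite area. We assume that $\Gamma$ is not elementary. It is then a free group of rank $r\geq2$, and its limit set is a Cantor set of dimension $\delta=\delta(X)\in(0,1)$. The geodesic flow is hyperbolic on its trapped set, which has dimension $2\delta+1$. The resolvent $(\Delta_X-s(1-s))^{-1}$ of the positive Laplacian has a meromorphic continuation to $s\in\C$. Its poles are the resonances, or scattering poles, of $X$, and they lie in the half-plane $\Re s\leq\delta$. We refer to \cite{Bor} for this theory. This article is about the counting function
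\[
N_X(\sigma,R)=\sharp\{\rho\text{ resonance of }X:\ \Re\rho\geq\sigma,\ |\Im\rho|\leq R\},
\]
where multiplicities are included, $\sigma$ is fixed and $R\to\infty$.

Upper bounds for this function are well developed. Zworski \cite{Zw99} proved that
\[
N_X(\sigma,R)=O(R^{1+\delta}),
\]
see also Guillop\'e, Lin and Zworski \cite{GLZ}. Better exponents for $\sigma>\delta/2$ were obtained by Naud \cite{Nau} and Dyatlov \cite{Dya}, and recently by Cunningham \cite{Cun} and Soares \cite{Soa}. The fractal Weyl conjecture predicts that $R^{1+\delta}$ is the true order of growth when the strip is wide enough \cite{LSZ,Zw17}.

Much less is known from below. Guillop\'e and Zworski \cite{GZ99} showed that for every $\eps>0$ there is a strip, which widens as $\eps\to0$, where the count is not $O(R^{1-\eps})$. Bounds with the same exponent were proved by Schenck \cite{Sch} for manifolds with Euclidean ends and hyperbolic trapping, under a separation assumption on the periods, and by Jin and Zworski \cite{JZ} and Jin and Tao \cite{JT} for Pollicott--Ruelle resonances. For $\delta>1/2$, Jakobson and Naud \cite{JN10} found large numbers of resonances in a sequence of unit discs, contained in a logarithmic neighbourhood of the critical line. None of these results gives a linear lower bound for $N_X$, although the hyperbolic cylinder, with its single trapped geodesic, already has linearly many resonances. To our knowledge, it was not known whether the count in a strip is superlinear, or even linear, for any surface of the above type.

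Our first result answers this question for almost every surface. Let $\scT$ be the Teichm\"uller space of such surfaces with a given topology, the lengths of the funnels being free. It has dimension $3r-3$, and we equip it with the Lebesgue measure of Fenchel--Nielsen coordinates.

\begin{thm}\label{thm:main}
Let $R_j\to\infty$ be any sequence. For almost every $X\in\scT$, the following holds.

(i) For every $\sigma<0$,
\[
\limsup_{j\to\infty}\frac{N_X(\sigma,R_j)}{R_j}>0.
\]

(ii) For every $\sigma<-\delta(X)$,
\[
\limsup_{j\to\infty}\frac{N_X(\sigma,R_j)}{R_j\log R_j}>0.
\]
\end{thm}

Since the sequence is arbitrary, the theorem gives a bound on average for all large $R$. It also has a consequence for the essential spectral gap
\[
G(X)=\inf\{\sigma:\ X\text{ has finitely many resonances with }\Re\rho\geq\sigma\}.
\]
Jakobson and Naud \cite{JN12} conjectured that $G(X)=\delta/2$. Outside the arithmetic case, their lower bound is $\delta(1-2\delta)/2$, which is positive only for $\delta<1/2$.

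\begin{cor}\label{cor}
For almost every $X\in\scT$ we have $G(X)\geq0$. Moreover, if $E\subset\scT$ has positive measure, there is $c>0$ such that for all large $R$,
\[
\int_E N_X(-1,R)\,dX\geq cR\log R .
\]
\end{cor}

Our second result concerns specific surfaces, for which we gain a power of $R$.

\begin{thm}\label{thm:arith}
Assume that all elements of $\Gamma$ have integer traces and that $\delta>3/4$. For every $\sigma<-1/4$ and $\eps>0$, we have for all large $R$
\[
N_X(\sigma,R)\geq R^{\delta+\frac14-\eps}.
\]
\end{thm}

This applies to the convex co-compact subgroups of $\mathrm{PSL}_2(\Z)$ with $\delta>3/4$, see \cite{JN10} for examples. The use of the multiplicities of the length spectrum, and the threshold $3/4$, come from that paper. What we add is a fourth moment estimate, which turns information on some frequencies into a bound for the total count.

Neither theorem reaches the exponent $1+\delta$, so the fractal Weyl conjecture remains open. Theorem \ref{thm:main} also leaves out a null set of surfaces, which we are not able to describe.

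Let us explain the proof of Theorem \ref{thm:main}. We start from the idea of \cite{Sch}: use the trace formula at a time $T$ of order $\log R$, so that the deep resonances become negligible, and arrange that only a few of the exponentially many closed geodesics contribute. In \cite{Sch} this is done with a test function supported in an exponentially small gap of the length spectrum. Such a function only resolves frequencies at a scale $R^{\eps}$, and this is the source of the loss in $R^{1-\eps}$.

We isolate geodesics in another way. We deform $X$ so that all closed geodesics except one and its iterates get longer. For an imaginary deformation parameter of size $T/R$, the oscillating factors in the trace formula become damping factors, and only one explicit family of geodesics survives. We encode the trace formula in a Hankel operator, whose approximate rank is bounded by the number of resonances, as in Kronecker's theorem. The surviving family gives a large rank, and subharmonicity carries this information back to real parameters. This last step is inspired by Herman's bound for Lyapunov exponents \cite{Her}, and by the work of Christiansen and Hislop on generic resonance counting in discs \cite{Chr,CH}. The deformation is a strip deformation in the sense of Thurston, see \cite{DGK}.

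\section{The trace formula for resonances}\label{sec:trace}

Denote by $\scP$ the set of oriented closed geodesics of $X$, iterates included. For $\gamma\in\scP$, let $\ell(\gamma)$ be its length, $\ell^\sharp(\gamma)$ its primitive length, and
\[
w(\gamma)=\frac{\ell^\sharp(\gamma)}{1-e^{-\ell(\gamma)}}.
\]
The prime geodesic theorem \cite{Lal} states that
\begin{equation}\label{eq:pgt}
\sharp\{\gamma\text{ primitive}:\ \ell(\gamma)\leq t\}\sim\frac{e^{\delta t}}{\delta t},\qquad t\to\infty.
\end{equation}

Let $\scZ_X$ be the set of zeros of the Selberg zeta function of $X$, repeated with multiplicity. It consists of the resonances and of the points $-k$, $k\geq0$, taken $(2k+1)(r-1)$ times \cite{PP,Bor}. All its points satisfy $\Re\rho<1$, and only finitely many satisfy $\Re\rho>1/2$. By \cite{GZ95} and \cite{Zw99,GLZ}, for any $\delta_1\in[\delta,1]$ there is $C_0>0$ such that for $t\geq1$,
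\begin{equation}\label{eq:upper}
\sharp\{\rho\in\scZ_X:|\rho|\leq t\}\leq C_0t^2,\qquad
\sharp\{\rho\in\scZ_X:|\rho|\leq t,\ \Re\rho\geq-3\}\leq C_0t^{1+\delta_1}.
\end{equation}
In terms of $\scZ_X$, the trace formula of Guillop\'e and Zworski (\cite{GZ99}, \cite[Chapter 11]{Bor}) reads
\begin{equation}\label{eq:trace}
\sum_{\gamma\in\scP}w(\gamma)\varphi(\ell(\gamma))=\sum_{\rho\in\scZ_X}\int e^{\rho t}\varphi(t)\,dt,\qquad\varphi\in C_0^\infty((0,\infty)).
\end{equation}

\subsection{Hankel operators}

We write $s_1(A)\geq s_2(A)\geq\dots$ for the singular values of a compact operator $A$, and $\|A\|_p$ for its Schatten norms. Fix a nonzero function $\psi\in C_0^\infty((\frac14,\frac12))$ with $0\leq\psi\leq1$, and set
\[
\phi(v)=\frac1{2\pi}\int\psi(\xi)e^{i\xi v}\,d\xi .
\]
This function is entire, and its restriction to $\R$ is in the Schwartz class. Given $\eta\in(0,1)$, let $\chi\in C_0^\infty((-\frac\eta2,\frac\eta2))$ be equal to $1$ near $0$. Our test functions will be translates of
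\[
\varphi_R(t)=R\,\phi(Rt)\chi(t).
\]
For a measurable set $\Omega\subset[T/2,T]$ and $|\tau_0|\leq1/2$, let $K$ be the operator on $L^2(\Omega)$ with kernel
\begin{equation}\label{eq:K}
K(x,y)=\sum_{\gamma\in\scP}w(\gamma)\,\varphi_R(\ell(\gamma)-x-y-\tau_0).
\end{equation}

\begin{prop}\label{prop:upper}
Let $-1<\sigma<0$, $0<\nu\leq2$ and $\kappa>0$ satisfy $\nu\delta_1+\sigma\leq-2\kappa$, and let $R=e^{\nu T}$ with $T\geq2$. If $X$ satisfies \eqref{eq:upper}, then
\[
s_j(K)\leq CT^2e^{-2\kappa T}\qquad\text{for all } j\geq N_X(\sigma,R)+r+R/T .
\]
The constant $C$ depends only on $C_0$, $\nu$, $\psi$ and $\chi$.
\end{prop}

\begin{proof}
By \eqref{eq:trace},
\[
K(x,y)=\sum_{\rho\in\scZ_X}c_R(\rho)\,e^{\rho\tau_0}e^{\rho x}e^{\rho y},\qquad c_R(\rho)=\int\varphi_R(t)e^{\rho t}\,dt,
\]
so each zero contributes an operator of rank at most one. Write $\beta=\Re\rho$. We always have $|c_R(\rho)|\leq Ce^{|\beta|/2}$. Moreover
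\[
c_R(\rho)=\frac1{2\pi}\int\psi(\xi/R)\int\chi(t)e^{(\rho+i\xi)t}\,dt\,d\xi .
\]
If $|\rho|>R$, then $|\rho+i\xi|\geq|\rho|/2$ on the support of the integrand, and integrations by parts in $t$ give $|c_R(\rho)|\leq C_Ne^{|\beta|/2}R|\rho|^{-N}$ for any $N$.

The trace norm of the operator with kernel $e^{\rho x}e^{\rho y}$ is $\int_\Omega e^{2\beta x}dx$. This is at most $Te^{\beta T}$ if $\beta\leq0$, and at most $Te^{2T}$ if $0<\beta<1$.

Let $K_0$ be the sum of the terms with $|\rho|\leq R$ and $\beta\geq\sigma$. Its rank is at most $N_X(\sigma,R)+r-1$. We split the other terms into three groups: $|\rho|\leq R$ and $-3\leq\beta<\sigma$; $|\rho|\leq R$ and $\beta<-3$; and $|\rho|>R$. Using \eqref{eq:upper} we find
\[
\|K-K_0\|_1\leq CTR^{1+\delta_1}e^{\sigma T}+CTR^2e^{-3T}+C_NTe^{2T}R^{3-N}\leq CTRe^{-2\kappa T},
\]
if $N$ is large in terms of $\nu$. Since $s_j(K-K_0)\leq\|K-K_0\|_1/j$, the result follows.
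\end{proof}

\section{Schottky groups and their deformations}\label{sec:schottky}

Let $X_*\in\scT$. Its group is a classical Schottky group \cite{But,Bor}. This means that there are open discs $D_a\subset\C$, $a\in\{\pm1,\dots,\pm r\}$, centred on $\R$ and with disjoint closures, and generators $g_1,\dots,g_r$ with the following property: if $g_{-a}=g_a^{-1}$, then $g_a$ maps the exterior of $\overline{D}_{-a}$ onto $D_a$. We lift the generators to $\SL$, with $\Tr g_1>2$, and call $\bg_*$ the resulting tuple. There are compact sets $D_a'\subset D_a$ such that
\begin{equation}\label{eq:pingpong}
g_a(\overline D_b)\subset D'_a,\qquad b\neq-a,
\end{equation}
for all tuples $\bg=(g_1,\dots,g_r)$ close to $\bg_*$, even complex ones.

A small neighbourhood $\cU$ of $\bg_*$ in $\SL^r$ is mapped onto a neighbourhood of $X_*$ in $\scT$ by a submersion. It is therefore enough to prove Theorem \ref{thm:main} for almost every $\bg\in\cU$.

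Closed geodesics correspond to nonempty cyclically reduced words $g_{a_1}\cdots g_{a_m}$, up to cyclic permutation, and $\ell(\gamma)$ is comparable to $m$. We denote by $k(\gamma)$ the number of letters with $|a_p|\geq2$.

\subsection{A lengthening deformation}

For $j\geq2$, choose a geodesic of $\HH^2$ orthogonal to $\partial D_j$. Let $Y_j\in\mathfrak{sl}_2(\R)$ generate the translation along it in the direction of $D_j$. For $\bg\in\cU$ we set
\[
\bg_\theta=(g_1,e^{\theta Y_2}g_2,\dots,e^{\theta Y_r}g_r).
\]
Let $X_\theta$ be the corresponding surface, and $\ell_\theta(\gamma)$, $w_\theta(\gamma)$ its lengths and weights. We omit the index when $\theta=0$, and a dot denotes the derivative at $\theta=0$.

\begin{lem}\label{lem:deform}
If $\cU$ is small enough, there are $c_1,C,\theta_0>0$ with the following property. For all $\bg\in\cU$ and $\gamma\in\scP$, the function $\ell_\theta(\gamma)$ extends holomorphically to $|\theta|<\theta_0$, and
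\[
\dot\ell(\gamma)\geq c_1k(\gamma),\qquad|\dot\ell(\gamma)|\leq C\ell(\gamma),\qquad|\ell_\theta(\gamma)-\ell(\gamma)-\theta\dot\ell(\gamma)|\leq C|\theta|^2\ell(\gamma).
\]
\end{lem}

\begin{proof}
Let $\gamma$ correspond to $g_{a_1}\cdots g_{a_m}$, and let $\gamma_{(p)}$ be the cyclic permutation of this word starting with $g_{a_p}$. By \eqref{eq:pingpong}, for small complex $\theta$ the map $\gamma_{(p)}$ has an attracting fixed point $z_p\in D'_{a_p}$, which is holomorphic in $\theta$. We have
\[
\ell_\theta(\gamma)=-\sum_p\log g_{a_p}'(z_{p+1}),
\]
where the generators are those of $\bg_\theta$ and indices are taken modulo $m$. Each term is holomorphic and uniformly bounded. Cauchy's inequalities give the last two estimates.

For the first one, let $g$ be hyperbolic and $Y\in\mathfrak{sl}_2(\R)$. Differentiating the trace in an eigenbasis of $g$, we see that the derivative at $\theta=0$ of the translation length of $e^{\theta Y}g$ is the component of the Killing field $Y$ along the oriented axis of $g$. This component is constant on the axis. Put $Y_{\pm1}=0$ and $Y_{-j}=-g_j^{-1}Y_jg_j$ for $j\geq2$, so that every letter $g_a$ is deformed into $e^{\theta Y_a}g_a$. Then $\dot\ell(\gamma)$ is the sum over $p$ of the components of $Y_{a_p}$ along the axis of $\gamma_{(p)}$.

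If $\bg=\bg_*$ and $|a|\geq2$, the field $Y_a$ is normal to $\partial D_a\cap\HH^2$ and points into $D_a$. It therefore has a positive component along every geodesic going from some $D_b'\cap\R$, $b\neq a$, to $D'_a\cap\R$. By compactness these components are bounded below by some $c_1>0$, and this remains true for $\bg$ close to $\bg_*$. The axis of $\gamma_{(p)}$ is such a geodesic, with $a=a_p$ and $b=-a_{p-1}$.
\end{proof}

\subsection{Two families of closed geodesics}

Let $\ell_0$ be the translation length of $g_1$. The two parts of Theorem \ref{thm:main} are treated together, and we distinguish them by an index $\iota\in\{1,2\}$. For $n\geq1$ we set
\[
\gamma_n=g_1^n\quad(\iota=1),\qquad\gamma_n=g_1^ng_2\quad(\iota=2).
\]
The next lemma, proved in Section \ref{sec:separation}, takes the place of a separation assumption on the length spectrum.

\begin{lem}\label{lem:sep}
For almost every $\bg\in\cU$ and for $\iota\in\{1,2\}$, there are real numbers $L,\dot L,c_0$, with $c_0\neq0$ if $\iota=2$, and constants $d_0>0$, $0<\eta<\min(1,\ell_0/10)$ such that:

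(a) as $n\to\infty$,
\[
\ell(\gamma_n)=n\ell_0+L+c_0e^{-n\ell_0}+O(e^{-2n\ell_0}),\qquad\dot\ell(\gamma_n)=\dot L+O(e^{-n\ell_0});
\]

(b) every long enough $\gamma\in\scP$ with $\dist(\ell(\gamma)-L,\ell_0\Z)\leq3\eta$ is either one of the $\gamma_n^{\pm1}$, or satisfies $\dot\ell(\gamma)\geq\dot L+d_0$.
\end{lem}

Fix such a tuple $\bg$ and a number $0<\kappa<1/10$. We relate the frequency $R$ to the time $T$ by
\begin{equation}\label{eq:param}
R=e^{\nu_\iota T},\qquad\nu_1=\kappa,\quad\nu_2=1+3\kappa,
\end{equation}
and we put $M_1=R$, $M_2=RT$ and $U=12T/d_0$. Let
\[
\Omega=\Big\{x\in\big[\tfrac T2,(1+\kappa)\tfrac T2\big]:\ \dist\big(x-\tfrac L2,\ell_0\Z\big)\leq\eta\Big\}.
\]
For real $u$ with $|u|\leq T^2$, let $K(u)$ be the operator \eqref{eq:K} for the surface $X_{u/R}$, with $\tau_0=u\dot L/R$. Finally, denote by $P_y$ the probability measure $\frac{y\,du}{\pi(u^2+y^2)}$ on $\R$. Our main estimate is proved in Section \ref{sec:proof}.

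\begin{prop}\label{prop:lower}
There is $c>0$ such that for all large $T$,
\[
P_U\Big\{u\in[-T^2,T^2]:\ s_{\lceil cM_\iota\rceil}(K(u))\geq\tfrac12e^{-\kappa T}\Big\}\geq\frac{\kappa}{10}.
\]
\end{prop}

\section{Counting scattering poles}

In this section we deduce Theorem \ref{thm:main} and its corollary from Lemma \ref{lem:sep} and Proposition \ref{prop:lower}. The Selberg zeta function is the Fredholm determinant of a transfer operator \cite{GLZ}, and depends continuously on $\bg$. Hence $\delta$ and all the counting functions below are measurable functions of $\bg$.

\subsection{Proof of Theorem \ref{thm:main}}

Suppose that part (i) or part (ii) fails on a set of positive measure in $\cU$, and let $\iota=1$ or $\iota=2$ accordingly. Since $N_X(\sigma,R)$ is non-increasing in $\sigma$, we may restrict to rational values $\sigma\in(-1,0)$. Passing to a subset and using Egorov's theorem, we find a set $E\subset\cU$ of positive measure and numbers $\sigma,\delta_1,C_0$ such that:
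\begin{itemize}
\item $\delta_1=1$ if $\iota=1$, and $\delta_1<-\sigma$ if $\iota=2$;
\item all the surfaces of $E$ satisfy \eqref{eq:upper};
\item uniformly on $E$, $N_X(\sigma,R_j)$ is $o(R_j)$ if $\iota=1$, and $o(R_j\log R_j)$ if $\iota=2$.
\end{itemize}
Choose $\kappa\in(0,1/10)$ so small that $\nu_\iota\delta_1+\sigma\leq-2\kappa$.

The flow $\bg\mapsto\bg_\theta$ has no fixed points, so in suitable local coordinates it is a translation. By the theorems of Fubini and Lebesgue, for almost every $\bg\in E$ the origin is a density point of
\[
I=\{\theta\in\R:\ \bg_\theta\in E\}.
\]
Fix such a $\bg$ for which Lemma \ref{lem:sep} also holds. Take $R=R_j$ and define $T$ by \eqref{eq:param}. As $j\to\infty$ we have $U/R\to0$, hence
\[
P_U\{u:\ u/R\in I\}=P_{U/R}(I)\longrightarrow1 .
\]
We also have $P_U\{|u|>T^2\}=O(1/T)$. By Proposition \ref{prop:lower}, for every large $j$ there is therefore some $u\in[-T^2,T^2]$ with
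\[
\bg_{u/R}\in E\qquad\text{and}\qquad s_{\lceil cM_\iota\rceil}(K(u))\geq\tfrac12e^{-\kappa T}.
\]
On the other hand, $N_X(\sigma,R)+r+R/T=o(M_\iota)$ uniformly on $E$. Proposition \ref{prop:upper}, applied to $X_{u/R}$, then gives
\[
s_{\lceil cM_\iota\rceil}(K(u))\leq CT^2e^{-2\kappa T}
\]
for large $j$, with $C$ independent of $j$. This is a contradiction, and the theorem is proved.

\subsection{Proof of Corollary \ref{cor}}

The inequality $G(X)\geq0$ follows from part (i). If the second statement were false, the functions $N_X(-1,R_j)/(R_j\log R_j)$ would tend to $0$ in $L^1(E)$ for some sequence $R_j\to\infty$. A subsequence would tend to $0$ almost everywhere on $E$. Since $-1<-\delta(X)$, this contradicts part (ii).

\section{Surfaces with integer traces}

We now prove Theorem \ref{thm:arith}. We may assume that $-1<\sigma<-1/4$ and that $\eps<-\sigma-1/4$. Let $\chi_0\in C_0^\infty((-1,1))$ be non-negative and equal to $1$ on $[-\frac12,\frac12]$. Put $T=\log R$ and
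\[
\Sigma(t)=\sum_{\gamma\in\scP}w(\gamma)\chi_0(\ell(\gamma)-T)e^{-it\ell(\gamma)}=\sum_na_ne^{-it\lambda_n}.
\]
Here $\lambda_n$ is defined by $2\cosh(\lambda_n/2)=n$, the sum runs over integers $n\asymp R^{1/2}$, and $a_n\geq0$. By \eqref{eq:pgt} we have $\sum a_n\geq cR^\delta$, so that the Cauchy--Schwarz inequality yields
\[
A:=\sum_na_n^2\geq cR^{2\delta-\frac12}.
\]
The frequencies $\lambda_n$ are $cR^{-1/2}$-separated. By the mean value theorem of Montgomery and Vaughan \cite{MV},
\[
\int_R^{2R}|\Sigma|^2dt=\big(R+O(R^{1/2})\big)A .
\]

For the fourth moment, take a Schwartz function $f\geq0$ with $f\geq1$ on $[1,2]$, whose Fourier transform is supported in $[-1,1]$. Inserting $f(t/R)$, we get
\[
\int_R^{2R}|\Sigma|^4dt\leq CR\sum a_{n_1}a_{n_2}a_{n_3}a_{n_4},
\]
where the sum is restricted by $|\lambda_{n_1}+\lambda_{n_2}-\lambda_{n_3}-\lambda_{n_4}|\leq1/R$. Since $\lambda_n=2\log n+O(1/R)$ and $n_1n_2\asymp R$, this restriction implies $|n_1n_2-n_3n_4|\leq C$. The sum is then at most
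\[
C\sum_q\Big(\sum_{n_1n_2=q}a_{n_1}a_{n_2}\Big)^2\leq C_\eps R^\eps A^2,
\]
by the Cauchy--Schwarz inequality and the divisor bound. H\"older's inequality now gives
\begin{equation}\label{eq:L1}
\int_R^{2R}|\Sigma|\,dt\geq\Big(\int_R^{2R}|\Sigma|^2dt\Big)^{3/2}\Big(\int_R^{2R}|\Sigma|^4dt\Big)^{-1/2}\geq cR^{\delta+\frac34-\frac\eps2}.
\end{equation}

On the other hand, the trace formula \eqref{eq:trace} shows that for any $N$,
\[
|\Sigma(t)|\leq C_N\sum_{\rho\in\scZ_X}R^{\Re\rho}e^{|\Re\rho|}(1+|\rho-it|)^{-N}.
\]
We integrate over $[R,2R]$. The zeros with $|\rho|>3R$, and the finitely many zeros with $\Re\rho>1/2$, contribute $O(1)$. We split the others according to whether $\Re\rho$ lies in $[\sigma,\frac12]$, in $[-3,\sigma)$ or in $(-\infty,-3)$. By \eqref{eq:upper} with $\delta_1=\delta$,
\[
\int_R^{2R}|\Sigma|\,dt\leq CR^{1/2}\big(N_X(\sigma,3R)+r\big)+CR^{1+\delta+\sigma}+C.
\]
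Comparing with \eqref{eq:L1}, we obtain $N_X(\sigma,3R)\geq cR^{\delta+\frac14-\frac\eps2}$ for large $R$. This proves Theorem \ref{thm:arith}.

\section{Separation of closed geodesics}\label{sec:separation}

This section contains the proof of Lemma \ref{lem:sep}. If $\iota=1$, we take $L=\dot L=c_0=0$ and $d_0=c_1$, and the lemma follows from Lemma \ref{lem:deform}. From now on $\iota=2$. Write
\[
g_1=e^{\ell_0/2}\Pi_++e^{-\ell_0/2}\Pi_-,
\]
where $\Pi_\pm$ are the spectral projectors. Matrix entries will refer to an eigenbasis of $g_1$. We will use the following fact.

\smallskip
$(*)$ \emph{If $\bg\in\cU$, a reduced word whose first and last letters are different from $g_{\pm1}$ has no vanishing entry.}
\smallskip

Indeed, by \eqref{eq:pingpong} such a word maps $D_1\cup D_{-1}$ outside $D_1\cup D_{-1}$. It cannot send a fixed point of $g_1$ to a fixed point of $g_1$.

\subsection{The lengths of the family}

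Let $\alpha=\Tr(\Pi_+g_2)$ and $\alpha'=\Tr(\Pi_-g_2)$ be the diagonal entries of $g_2$. By $(*)$ we have $\alpha\neq0$ and $\alpha\alpha'\neq1$. The equation
\[
2\cosh\frac{\ell(\gamma_n)}2=\big|\alpha e^{n\ell_0/2}+\alpha'e^{-n\ell_0/2}\big|
\]
shows that $\ell(\gamma_n)-n\ell_0$ is an analytic function of $(e^{-n\ell_0},\alpha,\alpha')$ for large $n$. Its Taylor expansion gives (a), with
\[
L=2\log|\alpha|,\qquad\dot L=\frac{2\dot\alpha}\alpha,\qquad c_0=\frac{2(\alpha\alpha'-1)}{\alpha^2}\neq0 .
\]
Here we used that $g_1$ does not depend on $\theta$.

\subsection{Limit words}

A closed geodesic with $k(\gamma)=k\geq1$ is represented by a word
\begin{equation}\label{eq:word}
g_1^{n_1}g_{a_1}g_1^{n_2}g_{a_2}\cdots g_1^{n_k}g_{a_k},\qquad|a_p|\geq2,
\end{equation}
where $n_p\neq0$ whenever $a_p=-a_{p-1}$, indices being taken modulo $k$. We call \emph{limit word} any formal expression obtained from \eqref{eq:word} by replacing at least one factor $g_1^{n_p}$ with $\Pi_+$ or $\Pi_-$. There are countably many limit words. The trace of a limit word $W$ is a product of entries of the subwords lying between consecutive projectors, so $\Tr W\neq0$ by $(*)$.

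We claim that for almost every $\bg\in\cU$,
\begin{equation}\label{eq:generic}
L\notin\ell_0\Z,\qquad2\log|\Tr W|-L\notin\ell_0\Z\quad\text{for all limit words }W\neq\Pi_+g_2,\ \Pi_-g_{-2}.
\end{equation}
Fix $g_1$. The functions $\alpha$ and $\Tr W$ are polynomials in $(g_2,\dots,g_r)$, which ranges over the connected manifold $\SL^{r-1}$, and $\alpha$ is not constant. By Fubini's theorem, it suffices to show that $\Tr W$ is not a constant multiple of $\alpha$ on this manifold.

If $k=1$, then $\Tr W$ is a diagonal entry of some $g_j$, $j\geq2$, different from the entry $\alpha$, and the assertion is clear.

If $k\geq2$, choose lines $e_a\subset\R^2$, $|a|\geq2$, which are not eigenlines of $g_1$ and lie in distinct orbits of the group generated by $g_1$. Let $Q_a$ be the projector onto $e_a$ along $e_{-a}$. We evaluate our polynomials at
\[
g_a=e^{t/2}Q_a+e^{-t/2}Q_{-a},\qquad t\to+\infty .
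\]
Then $\alpha=O(e^{t/2})$, while
\[
\Tr W=e^{kt/2}\big(\Tr(B_1Q_{a_1}\cdots B_kQ_{a_k})+o(1)\big),
\]
where each $B_p$ is a power of $g_1$ or one of the $\Pi_\pm$. The last trace vanishes only if $B_pe_{a_p}\subset e_{-a_{p-1}}$ for some $p$. By our choice of lines, this would require $B_p=\mathrm{Id}$ and $a_p=-a_{p-1}$, which is excluded. Hence $\Tr W$ grows faster than $\alpha$, and \eqref{eq:generic} is proved.

\subsection{End of the proof}

Assume \eqref{eq:generic} and take $d_0=1$. If (b) fails for every $\eta$, there is a sequence of closed geodesics $\gamma$, none of the form $\gamma_n^{\pm1}$, with
\[
\ell(\gamma)\to\infty,\qquad\dist(\ell(\gamma)-L,\ell_0\Z)\to0,\qquad\dot\ell(\gamma)<\dot L+1.
\]
By Lemma \ref{lem:deform}, $k(\gamma)$ is bounded. It is eventually nonzero, because $L\notin\ell_0\Z$. After extracting a subsequence, $k$ and the letters $a_p$ in \eqref{eq:word} are constant, and each $n_p$ is constant or tends to $\pm\infty$. At least one of them is unbounded.

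Now $e^{-|n|\ell_0/2}g_1^n\to\Pi_\pm$ as $n\to\pm\infty$. If $q$ is the sum of the unbounded $|n_p|$, it follows that
\[
\ell(\gamma)=q\ell_0+2\log|\Tr W|+o(1)
\]
for the corresponding limit word $W$. Thus $2\log|\Tr W|-L\in\ell_0\Z$, and $W$ is $\Pi_+g_2$ or $\Pi_-g_{-2}$. Our geodesics are then represented by $g_1^ng_2$ or $g_1^{-n}g_2^{-1}$ with $n>0$. These are $\gamma_n$ and $\gamma_n^{-1}$, a contradiction. The lemma is proved.

\section{Proof of Proposition \ref{prop:lower}}\label{sec:proof}

In this section, $T$ is large and the constants may depend on $\bg$, $\iota$ and $\kappa$. By \eqref{eq:param}, any fixed power of $e^T$ times $O(R^{-\infty})$ is still $O(R^{-\infty})$.

\subsection{Extension to complex parameters}

For $\ell\in\R$ and $v\in\C$, let $S(\ell,v)$ be the operator on $L^2(\Omega)$ with kernel $R\phi(R(\ell-x-y)+v)$. If $f$ is extended by $0$ outside $\Omega$ and $D=-i\partial$, then
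\begin{equation}\label{eq:S}
S(\ell,v)f(x)=\big(\psi(D/R)e^{ivD/R}f\big)(\ell-x).
\end{equation}
Hence $S(\ell,v)$ is entire in $v$, and
\begin{equation}\label{eq:Snorm}
\|S(\ell,v)\|\leq\max\big(e^{-\Im v/4},e^{-\Im v/2}\big),\qquad\|S(\ell,v)-S(\ell,0)\|\leq C|v|\ \text{ if }|v|\leq1 .
\end{equation}

Let $\scP_T$ be the set of $\gamma\in\scP$ with $\dist(\ell(\gamma),\Omega+\Omega)\leq\eta$. These geodesics have lengths in $[T-1,(1+\kappa)T+1]$, and Lemma \ref{lem:sep}(b) applies to them. By \eqref{eq:pgt}, $\sum_{\scP_T}w(\gamma)\leq CTe^{(1+\kappa)T}$. For complex $u$ with $|u|\leq T^2$, we define
\[
H(u)=\sum_{\gamma\in\scP_T}w_{u/R}(\gamma)\,S\big(\ell(\gamma),v_\gamma(u)\big),\qquad v_\gamma(u)=R\big(\ell_{u/R}(\gamma)-\ell(\gamma)\big)-u\dot L .
\]
By Lemma \ref{lem:deform} this family is holomorphic, and for $\gamma\in\scP_T$,
\begin{equation}\label{eq:v}
v_\gamma(u)=u\big(\dot\ell(\gamma)-\dot L\big)+O(T^5/R),\qquad w_{u/R}(\gamma)=w(\gamma)\big(1+O(T^2/R)\big).
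\end{equation}

For real $u$, only geodesics of $\scP_T$ contribute to $K(u)$, because $\chi$ is supported in $(-\frac\eta2,\frac\eta2)$ and the relative change of the lengths is $O(T^2/R)$. Removing $\chi$ changes each term of the kernel by $O(R^{-\infty})$. Therefore
\begin{equation}\label{eq:KH}
\|K(u)-H(u)\|=O(R^{-\infty}),\qquad u\in[-T^2,T^2].
\end{equation}

Now let $u$ belong to the half-disc $\mathcal D=\{|u|\leq T^2,\ \Im u\geq0\}$. By Lemma \ref{lem:sep} and \eqref{eq:v}, the $O(T)$ geodesics $\gamma_n^{\pm1}\in\scP_T$ satisfy $v_\gamma(u)=O(T^2e^{-T}+T^5/R)$. All the other geodesics of $\scP_T$ satisfy $\Im v_\gamma(u)\geq d_0\Im u-1$. Using \eqref{eq:Snorm}, we get first that
\begin{equation}\label{eq:Hnorm}
\|H(u)\|\leq e^{2T},\qquad u\in\mathcal D .
\end{equation}
At the point $u=iU$, the terms of the second kind have total norm $O(e^{2T}e^{-3T})$. Consequently,
\begin{equation}\label{eq:Hflat}
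\|H(iU)-H^\flat\|=o(1),\qquad H^\flat=2\sum_{n:\ \gamma_n\in\scP_T}w(\gamma_n)S(\ell_n,0),
\end{equation}
where $\ell_n=\ell(\gamma_n)$. The factor $2$ accounts for the two orientations.

\subsection{Singular values of the surviving family}

\begin{lem}\label{lem:rank}
There is $c_2>0$ such that $H^\flat$ has at least $c_2M_\iota$ singular values larger than $c_2$.
\end{lem}

\begin{proof}
The sum defining $H^\flat$ has $O(T)$ terms. Their weights are comparable to $\bar w$, where $\bar w=1$ if $\iota=1$, and $\bar w=T$ if $\iota=2$. We estimate three Schatten norms.

By \eqref{eq:S}, $S(\ell,0)$ is the product of two operators containing $\psi^{1/2}(D/R)$, each with squared Hilbert--Schmidt norm at most $|\Omega|R$. Hence
\begin{equation}\label{eq:S1}
\|H^\flat\|_1\leq C\bar wRT^2 .
\end{equation}

The kernel of $H^\flat$ has the form $h(x+y)$, so that $\|H^\flat\|_2^2=\int|h|^2\,(1_\Omega*1_\Omega)$. There are at least $cT$ values of $n$ for which $\ell_n$ lies in the middle half of $[T,(1+\kappa)T]$. For such $n$ and $|\tau-\ell_n|\leq\eta/2$, we have
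\[
1_\Omega*1_\Omega(\tau)\geq cT,\qquad h(\tau)=2w(\gamma_n)R\phi(R(\ell_n-\tau))+O(R^{-\infty}).
\]
It follows that
\begin{equation}\label{eq:S2}
\|H^\flat\|_2^2\geq c\bar w^2RT^2 .
\end{equation}

Finally, we expand $\|H^\flat\|_4^4=\Tr\big((H^\flat)^*H^\flat\big)^2$ as a sum over quadruples $(n_1,\dots,n_4)$ of integrals over $\Omega^4$. Put $t_p=\ell_{n_p}-x_p-x_{p+1}$, with $x_5=x_1$. Then
\[
t_1-t_2+t_3-t_4=\Delta:=\ell_{n_1}-\ell_{n_2}+\ell_{n_3}-\ell_{n_4}.
\]
Taking $x_1,t_1,t_2,t_3$ as variables, we find for any $N$
\[
\int_{\Omega^4}\prod_{p=1}^4R|\phi(Rt_p)|\,dx\leq C_NRT(1+R|\Delta|)^{-N}.
\]
If $n_1+n_3\neq n_2+n_4$, then $|\Delta|\geq\ell_0/2$ and the term is negligible. This leaves $O(T^3)$ quadruples.

If $\iota=2$, we can discard more. Suppose that $n_1+n_3=n_2+n_4$ and $\{n_1,n_3\}\neq\{n_2,n_4\}$. By symmetry we may assume that $n_1$ is the smallest index, and then $n_2,n_4>n_1$. With $z=e^{-\ell_0}$,
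\[
z^{n_1}-z^{n_2}+z^{n_3}-z^{n_4}=z^{n_1}(1-z^{n_2-n_1})(1-z^{n_4-n_1})\geq(1-z)^2z^{n_1}.
\]
Since $c_0\neq0$, Lemma \ref{lem:sep}(a) gives $|\Delta|\geq ce^{-(1+\kappa)T}$, that is, $R|\Delta|\geq ce^{2\kappa T}$. These terms are negligible too, and only $O(T^2)$ quadruples remain. In both cases we have obtained
\begin{equation}\label{eq:S4}
\|H^\flat\|_4^4\leq C\bar w^4\,\frac{R^2T^4}{M_\iota}.
\end{equation}

Let $c'>0$ be small. By \eqref{eq:S1} and \eqref{eq:S2}, the singular values not exceeding $c'\bar w$ account for at most half of $\|H^\flat\|_2^2$. By the Cauchy--Schwarz inequality, the number of the other ones is at least $\|H^\flat\|_2^4/(4\|H^\flat\|_4^4)$. This is bounded below by $cM_\iota$, in view of \eqref{eq:S2} and \eqref{eq:S4}.
\end{proof}

\subsection{Back to real parameters}

Let $M=\lceil c_2M_\iota\rceil$ and
\[
F(u)=\log\Big\|\bigwedge\nolimits^{M}H(u)\Big\|=\sum_{j=1}^M\log s_j(H(u)).
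\]
Being the logarithm of the norm of a holomorphic family of operators, $F$ is subharmonic near $\mathcal D$. By \eqref{eq:Hnorm}, \eqref{eq:Hflat} and Lemma \ref{lem:rank},
\[
F\leq2MT\ \text{ on }\mathcal D,\qquad F(iU)\geq-CM .
\]
Put $m=\lceil\kappa M/8\rceil$, and let $B$ be the set of $u\in[-T^2,T^2]$ with $s_m(H(u))<e^{-\kappa T}$. For $u\in B$,
\[
F(u)\leq2(m-1)T-(M-m+1)\kappa T\leq-\frac\kappa4MT .
\]
Let $\omega$ be the harmonic measure of $\mathcal D$ at the point $iU$. The inequality $F(iU)\leq\int F\,d\omega$ gives
\[
-\frac CT\leq2\big(1-\omega(B)\big)-\frac\kappa4\,\omega(B),
\]
and therefore $1-\omega(B)\geq\kappa/9$ for large $T$.

The circular part of $\partial\mathcal D$ has harmonic measure $O(U/T^2)=O(1/T)$. On the diameter, $\omega$ is bounded by $P_U$, the harmonic measure of the upper half-plane at $iU$. Hence
\[
P_U\big([-T^2,T^2]\setminus B\big)\geq\frac\kappa{10}.
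\]
On this set, \eqref{eq:KH} shows that $s_m(K(u))\geq\frac12e^{-\kappa T}$. The proposition follows, with $c=\kappa c_2/8$.

\end{document}
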